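\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Synchronization of dissipative systems]{Every dissipative system can be synchronized by additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the global hypothesis in the theory of synchronization by noise, the contraction of large sets, holds automatically for dissipative equations with additive noise. Hence the random attractor is a single point if and only if the flow is locally asymptotically stable, and in particular whenever the top Lyapunov exponent is negative. The drift need not be monotone anywhere, the noise may be fractional, and for reaction-diffusion systems it may be highly degenerate. We also prove that every drift with $\la b(x),x\ra/|x|\to-\infty$ and at most exponential growth of $Db$ is synchronized by some bounded stationary noise of mean zero. For coercive reaction-diffusion systems with any elliptic diffusion matrix, a spatially constant noise with finitely many states suffices. These results rest on one fact: some convex combination of translates of a dissipative vector field is exponentially stable. Its proof identifies the dual obstruction with a L\'evy process.
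\end{abstract}
\maketitle

\section{Introduction}

This paper concerns synchronization by noise for equations of the form
\begin{equation}\label{eq:sde}
 dX_t=b(X_t)\,dt+d\xi_t\quad\text{on }\R^d
\end{equation}
and for the corresponding reaction-diffusion systems. Synchronization means that the random attractor consists of one point. All solutions driven by the same path of $\xi$ then merge, uniformly over compact sets of initial conditions.

Flandoli, Gess and Scheutzow \cite{FGS} split this property into a local and a global part. The local part is asymptotic stability, which follows from a negative top Lyapunov exponent. The global part asks that, with positive probability, the noise squeezes large sets into small ones. For Brownian $\xi$ they verified it when $b$ is strictly monotone on arbitrarily large balls. For gradient systems without such convexity they obtained weak synchronization, which concerns finitely many initial points at a time and leaves the attractor undetermined. Two basic questions remain. Does local stability alone imply synchronization? And which systems can be synchronized by additive noise at all?

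We answer both questions for dissipative drifts, that is, under the condition
\[
 \limsup_{|x|\to\infty}\la b(x),x\ra<0,
\]
with the additional conditions at infinity stated below. Model examples are the Lorenz system and the complex Ginzburg--Landau equation
\begin{equation}\label{eq:cgl}
 \partial_tu=(1+i\alpha)\Delta u+u-(1+i\beta)|u|^2u ,
\end{equation}
whose nonlinearity is not monotone on any large ball if $|\beta|>\sqrt3$.

Our first result is that \emph{local stability is necessary and sufficient for synchronization} (Theorem \ref{thm:sde}). It holds for every dissipative drift, and for every coercive potential of polynomial growth, as soon as a random attractor exists. The noise can be Brownian, fractional Brownian or colored. A single invariant measure with negative top Lyapunov exponent thus forces the whole attractor to be a point, and every compact set then shrinks almost surely at least at the rate given by that exponent. Theorem \ref{thm:spde} extends this to reaction-diffusion systems, where only the spatially constant modes need to be forced. SPDE and degenerate noise are both among the open directions listed in \cite{FGS}.

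Our second result is that \emph{local stability can always be produced by noise}. If $\la b(x),x\ra/|x|\to-\infty$, then some smooth, bounded, stationary force of mean zero synchronizes \eqref{eq:sde}, however chaotic the unforced flow is (Theorem \ref{thm:pulses}). For polynomially coercive $b$ there is a law with finite support such that every ergodic process with this marginal synchronizes the system when it is run fast enough. The same spatially constant noise synchronizes the reaction-diffusion system with any elliptic diffusion matrix, on tori of every size (Theorem \ref{thm:fast}). In these two theorems the noise depends on $b$ and is not white.

Both results come from Theorem \ref{thm:average}. It gives, on any prescribed ball, points $z_j$ and convex weights $\pi_j$ such that
\[
 \Big\la \sum_j\pi_j\,b(x+z_j),\,x\Big\ra\le-\kappa|x|^2,\qquad \kappa>0 .
\]
A noise that switches rapidly between the values $z_j$ replaces $b$ by this average. If no such average existed, the Hahn--Banach theorem would provide a separating functional. This functional turns out to be a L\'evy--Khintchine triplet, and the associated L\'evy process satisfies $\E\la b(Y_t),Y_t\ra\ge0$ for all $t$. That is impossible, because $Y_t$ escapes to infinity.

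Section \ref{sec:rds} contains an abstract criterion for synchronization, Section \ref{sec:avg} the averaging theorem, and Section \ref{sec:appl} the results on SDE and SPDE.

\subsection{Comments on earlier work}
Synchronization is well understood for order-preserving systems \cite{FGS2}, including scalar reaction-diffusion equations with very degenerate noise \cite{BS}. On compact spaces there are criteria in terms of local stability and the two-point motion \cite{Bax,New}. In $\R^d$ and without order, the global step has been carried out under convexity at infinity \cite{FGS}, for small noise \cite{Tea}, and for particular models \cite{DELR,Vor}. Gess and Tsatsoulis \cite{GT} proved negativity of the top exponent for gradient systems of SPDE with small noise, and deduced synchronization under a further assumption on the potential. For fractional noise of large intensity, Blessing Neam\c tu and Ghani Varzaneh \cite{BG} showed, under a monotonicity assumption at infinity, that the sample measures are Dirac masses. For general random dynamical systems the sign of the exponent does not determine synchronization \cite{SV}. Also, dissipativity alone does not guarantee that an attractor exists \cite{CES}.

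Our second result is a nonlinear, additive counterpart of the theorem of Arnold, Crauel and Wihstutz \cite{ACW} that a linear system with negative trace can be stabilized by mean-zero multiplicative noise. That rapid oscillations replace a nonlinearity by an average is the classical principle of dither and vibrational control \cite{ZS,BBM}; see \cite{BHP} for a related effect in SPDE. These works study given averages or give sufficient conditions. The new point here is that a stable average always exists. The covariance identity \eqref{eq:cov} for infinitely divisible laws is known \cite{HPS,AH}. The corrected Lyapunov function in Theorem \ref{thm:fast} is a standard device \cite{BP}. Proposition \ref{pro:crit} adapts an argument of \cite{FGS} to noise with memory.

\subsection{Setting and notation}
Let $E$ be a separable Banach space and $\varphi$ a continuous random dynamical system (RDS) on $E$ over an ergodic flow $(\Omega,\F,\PP,\theta)$; see \cite{Arn}. We are given $\sigma$-algebras $\F_{s,t}$, increasing with the interval $[s,t]$, such that $\theta_r^{-1}\F_{s,t}=\F_{s+r,t+r}$ and $\varphi_t(\cdot,x)$ is $\F_{0,t}$-measurable. They are not assumed to be independent. Measurability is understood up to null sets.

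A \emph{weak attractor} is a random compact set $A$ such that $\varphi_t(\w,A(\w))=A(\theta_t\w)$ a.s.\ for each $t\ge0$, and
\[
 \sup_{x\in K}\operatorname{dist}\big(\varphi_t(\w,x),A(\theta_t\w)\big)\to0\quad\text{in probability}
\]
for each compact $K$. Every random compact set lies in a deterministic compact set with probability arbitrarily close to one \cite[Proposition 3.15]{Cra}. As in \cite{FGS}, \emph{synchronization} means that there is a weak attractor of the form $\{a(\w)\}$. We call $\varphi$ \emph{asymptotically stable on} a non-empty open set $U$ if $\PP(\diam\varphi_{t_n}(\cdot,U)\to0)>0$ for some deterministic $t_n\to\infty$.

An \emph{invariant measure} is a probability $\mu$ on $\Omega\times E$ with marginal $\PP$ that is preserved by $\Theta_t(\w,x)=(\theta_t\w,\varphi_t(\w,x))$. Suppose that $\varphi_t(\w,\cdot)$ is $C^1$ and that
\begin{equation}\label{eq:int}
 \int\log^+\sup_{t\le N,\ \|y\|\le1}\|D\varphi_t(\w,x+y)\|\,d\mu<\infty\quad\text{for all }N\in\mathbb N.
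\end{equation}
Then we set $\lambda(\mu)=\inf_N\frac1N\int\log\|D\varphi_N(\w,x)\|\,d\mu$. For ergodic $\mu$ this is the top Lyapunov exponent.

The drift $b\in C^1(\R^d;\R^d)$ will satisfy one of the following conditions, with constants $c,C>0$.
\begin{itemize}
\item[(D)] $\limsup_{|x|\to\infty}\la b(x),x\ra<0$ and $\|Db(x)\|\le Ce^{C|x|}$.
\item[(G)] $b=-\nabla V$, where $V(x)\to\infty$ as $|x|\to\infty$ and $D^2V$ grows at most polynomially.
\item[(P)] For some $p\ge1$, $\la b(x),x\ra\le C-c|x|^{p+1}$ and $\|Db(x)\|\le C(1+|x|^{p-1})$.
\end{itemize}
Note that (P) implies (D). Affine changes of variables keep the noise additive, so for \eqref{eq:sde} it is enough that (D) holds in some affine coordinates.

\section{Synchronization for RDS on Banach spaces}\label{sec:rds}

We first isolate the global property that is needed. It replaces both swift transitivity and contraction on large sets in \cite{FGS}.

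\begin{defn}
An open set $U$ is a \emph{target} if for every compact $K\subset E$ there is a $T>0$ such that
\[
 \PP\big(\Gamma\cap\{\varphi_T(\cdot,K)\subset U\}\big)>0
\]
for all $\Gamma\in\F_{-\infty,0}\vee\F_{T,\infty}$ with $\PP(\Gamma)>0$.
\end{defn}

For white noise the condition reduces, by independence, to $\PP(\varphi_T(\cdot,K)\subset U)>0$.

\begin{pro}\label{pro:crit}
Let $A$ be a weak attractor and $U$ a target. Then $\PP(A\subset U)>0$. If $\varphi$ is asymptotically stable on $U$, then synchronization occurs.
\end{pro}

\begin{proof}
\emph{Step 1:} $A$ is $\F_{-\infty,0}$-measurable. Choose compact sets $K_j$ with $\PP(A\subset K_j)\ge1-2^{-j}$. Choose $n_j$ such that, with probability at least $1-2^{-j}$, the set $A_j(\w)=\varphi_{n_j}(\theta_{-n_j}\w,K_j)$ lies within distance $1/j$ of $A(\w)$. By invariance, $\PP(A\subset A_j)\ge1-2^{-j}$. The Borel--Cantelli lemma gives $A_j\to A$ a.s.\ in the Hausdorff metric, and each $A_j$ depends only on the past.

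\emph{Step 2:} Taking $\Gamma=\{A\subset K\}$ with $K$ large gives $\PP(A(\theta_T\cdot)\subset U)>0$, which is the first claim. Now let $\Gamma_+=\{\diam\varphi_{t_n}(\cdot,U)\to0\}\in\F_{0,\infty}$ have positive probability. Choose $K$ with $\PP(A\subset K)>1-\PP(\Gamma_+)$, and let $T$ belong to $K$. The event $\Gamma=\{A\subset K\}\cap\theta_T^{-1}\Gamma_+$ has positive probability. On $\Gamma\cap\{\varphi_T(\cdot,K)\subset U\}$ we have $\diam A(\theta_{T+t_n}\w)\to0$ a.s. By stationarity and Fatou's lemma, $\PP(\diam A=0)>0$. This event is forward invariant, so it has probability one by ergodicity.
\end{proof}

The next lemma contains an elementary case of the stable manifold theorem. We say that a set $B$ \emph{shrinks at rate} $\gamma$ if $\limsup_{t\to\infty}t^{-1}\log\diam\varphi_t(\w,B)\le\gamma$.

\begin{lemma}\label{lem:local}
Let $\mu$ be an invariant measure satisfying \eqref{eq:int} and $\lambda(\mu)<0$.
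\begin{enumerate}
\item $\varphi$ is asymptotically stable on an open set $U$ with $\mu(\Omega\times U)>0$.
\item If synchronization occurs, then every compact set a.s.\ shrinks at rate $\lambda(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\gamma\in(\lambda(\mu),0)$. By monotone convergence there are $N$ and $s\in(0,1]$ such that
\[
 L(\w,x)=\sup_{\|y\|\le s}\|D\varphi_N(\w,x+y)\|
\]
satisfies $\int\log L\,d\mu<N\gamma$. By Birkhoff's theorem, on a set of positive $\mu$-measure there is a finite $C=C(\w,x)\ge1$ with $\prod_{i<k}L\circ\Theta_{iN}\le Ce^{kN\gamma}$ for all $k\ge0$. By induction and the mean value inequality, $\varphi_{kN}(\w,B(x,s/C))$ stays within distance $se^{kN\gamma}$ of $\varphi_{kN}(\w,x)$. By \eqref{eq:int}, the times between $kN$ and $(k+1)N$ cost a factor $e^{o(k)}$. So, on a set of positive $\mu$-measure, some ball around $x$ shrinks at rate $\gamma$.

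(1): On this set, some member $U$ of a fixed countable base contains $x$ and lies in that ball. One and the same $U$ works on a set of positive measure.

(2): Let $A=\{a\}$. Then $\mu$ is carried by the graph of $a$, since it is invariant and $a$ attracts compact sets. Let $\Gamma$ be the event that some ball $B(a(\w),r(\w))$, with $1/r(\w)\in\mathbb N$, shrinks at rate $\gamma$. It has positive probability, and by continuity it contains $\theta_t^{-1}\Gamma$ up to a null set for each $t\geq0$. Hence $\PP(\Gamma)=1$. For compact $K$, the probability that $\varphi_t(\w,K)\subset B(a(\theta_t\w),r(\theta_t\w))$ tends to one. Thus $K$ a.s.\ shrinks at rate $\gamma$. Let $\gamma\downarrow\lambda(\mu)$.
\end{proof}

\section{Averages of dissipative vector fields}\label{sec:avg}

\subsection{Existence of a stable average}
For a finitely supported probability measure $\eta=\sum_j\pi_j\delta_{z_j}$ on $\R^d$ we write
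\[
 b_\eta(x)=\sum_j\pi_j\,b(x+z_j).
\]

\begin{thm}\label{thm:average}
Assume (D) or (G), and let $0<R<\infty$. Then there are a finitely supported probability measure $\eta$ and $\kappa>0$ such that $b_\eta(0)=0$ and
\begin{equation}\label{eq:stable}
 \la b_\eta(x),x\ra\le-\kappa|x|^2\quad\text{for }|x|\le R.
\end{equation}
Under (P) the same holds with $R=\infty$.
\end{thm}

\begin{proof}
\emph{Step 1: Duality.} Let $\mathcal S$ be the compact space $[0,R]\times S^{d-1}$. Put $w(r)=r^2$ if $R<\infty$, and $w(r)=r^2\max(1,r)^{p-1}$ if $R=\infty$. For $z\in\R^d$ define a function on $\mathcal S$ by
\[
 g_z(r,e)=\frac{\la b(z+re)-b(z),re\ra}{w(r)}\quad(0<r<\infty),\qquad g_z(0,e)=\la Db(z)e,e\ra .
\]
If $R=\infty$, put $g_z(\infty,e)=-c$, with $c$ from (P). Each $g_z$ is bounded and upper semicontinuous. At $r=\infty$ this follows from (P) and $|b(x)|\le C(1+|x|^p)$. Write $g_\eta=\sum_j\pi_jg_{z_j}$ and consider the convex set
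\[
 \mathcal K=\big\{(g,v)\in C(\mathcal S)\times\R^d:\ g>g_\eta\text{ on }\mathcal S\text{ and }v=b_\eta(0)\text{ for some }\eta\big\}.
\]
If $(0,0)\in\mathcal K$, then $b_\eta(0)=0$ and $\max g_\eta<0$ for some $\eta$, and the theorem follows. Assume from now on that $(0,0)\notin\mathcal K$.

For each $m\ne0$, both (D) and (G) give $\la b(tm),m\ra<0$ for some $t>0$. So $0$ is an interior point of the convex hull of $b(\R^d)$. In particular there are $d+1$ points at which the values of $b$ are affinely independent. Using measures $\eta$ supported on these points and large functions $g$, we see that $\mathcal K$ has non-empty interior.

By the Hahn--Banach theorem there are a finite signed measure $\nu$ on $\mathcal S$ and $m\in\R^d$, not both zero, such that $\int g\,d\nu+\la m,v\ra\ge0$ on $\mathcal K$. Since $g$ may be increased at will, $\nu\ge0$. Taking $\eta=\delta_z$ and letting $g$ decrease to $g_z$, we obtain
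\begin{equation}\label{eq:dual}
 \la m,b(z)\ra+\int g_z\,d\nu\ge0\quad\text{for all }z\in\R^d.
\end{equation}

\emph{Step 2: Contradiction under (D) or (P).} Let $Q=\int_{\{r=0\}}e\otimes e\,d\nu$. Let $\Pi$ be the image of the measure $w(r)^{-1}1_{\{0<r<\infty\}}\nu$ under $(r,e)\mapsto re$. Then $\int|y|^2\Pi(dy)<\infty$. If $R<\infty$, then $\Pi$ has bounded support. If $R=\infty$, then $\int|y|^{p+1}\Pi(dy)<\infty$. For a vector field $f$ put
\[
 \mathcal Af(z)=\la m,f(z)\ra+\tr(Q\,Df(z))+\int\la f(z+y)-f(z),y\ra\,\Pi(dy).
\]
Then \eqref{eq:dual} says that $\mathcal Ab\ge c\,\nu(r=\infty)\ge0$. The triplet $(m,Q,\Pi)$ is not zero: otherwise this inequality would give $\nu(r=\infty)=0$, and so $\nu=0$ and $m=0$.

Let $Y$ be the L\'evy process with
\[
 \E e^{i\la k,Y_t\ra}=\exp t\Big(i\la m,k\ra-\tfrac12\la Qk,k\ra+\int\big(e^{i\la k,y\ra}-1-i\la k,y\ra\big)\Pi(dy)\Big).
\]
Differentiating in $k$ gives
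\[
 \E\big[Y_te^{i\la k,Y_t\ra}\big]=t\Big(m+iQk+\int y\big(e^{i\la k,y\ra}-1\big)\Pi(dy)\Big)\E e^{i\la k,Y_t\ra}.
\]
This is the identity
\begin{equation}\label{eq:cov}
 \E\la f(Y_t),Y_t\ra=t\,\E\,\mathcal Af(Y_t)
\end{equation}
for $f(x)=ve^{i\la k,x\ra}$. It extends to $f\in C_c^\infty$ by Fourier inversion, and to $f\in C^1_c$ by mollification.

It also holds for $f=b$. To see this, take a cut-off function $\chi$ and $f_l(x)=\chi(x/l)b(x)$. These fields satisfy the growth bound on $Db$ uniformly in $l\ge1$, and
\[
 |\la f_l(z+y)-f_l(z),y\ra|\le|y|^2\sup_{0\le s\le1}\|Df_l(z+sy)\|.
\]
By \cite[Theorem 25.3]{Sat}, $Y_t$ has all exponential moments if $R<\infty$, and a moment of order $p+1$ if $R=\infty$. So dominated convergence applies as $l\to\infty$.

We conclude that $\E\la b(Y_t),Y_t\ra\ge0$ for all $t$. On the other hand $|Y_t|\to\infty$ in probability, by the law of large numbers if $m\ne0$ and by the central limit theorem if $m=0$. The function $\la b(x),x\ra$ is bounded above and is below a negative constant outside a ball. Hence $\E\la b(Y_t),Y_t\ra<0$ for large $t$, a contradiction.

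\emph{Step 3: Contradiction under (G).} Here $R<\infty$, and we may assume $V\ge1$. Inequality \eqref{eq:dual} reads
\begin{equation}\label{eq:dualG}
 \la m,\nabla V(z)\ra+\int\!\!\int_0^1\partial_e^2V(z+sre)\,ds\,d\nu\le0 .
\end{equation}
If $\nu=0$, then $V(tm)$ is non-increasing in $t$, which is absurd. Otherwise let $\Sigma=\int e\otimes e\,d\nu$ and let $F$ be its range, so that $e\in F$ for $\nu$-a.e.\ $(r,e)$. Let $k_t$ be the density on $F$ of the Gaussian law $N(0,2t\Sigma)$, and let $G_t$ have law $N(tm,2t\Sigma)$. Put
\[
 V_t(y)=\E V(G_t+y)=\int_FV(tm+x)\,k_t(x-y)\,dx\quad(y\in F),\qquad u(t)=V_t(0).
\]
We have $u'(t)=\E\la m,\nabla V(G_t)\ra+\int\partial_e^2V_t(0)\,d\nu$. Subtracting the expectation of \eqref{eq:dualG} at $z=G_t$ gives
\[
 u'(t)\le\int\!\!\int_0^1\big(\partial_e^2V_t(0)-\partial_e^2V_t(sre)\big)\,ds\,d\nu\le C\sup_{y\in F,\ |y|\le R}\|D^3V_t(y)\|.
\]
For $t\ge1$, $|y|\le R$ and $|x|\le t^{7/12}$,
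\[
 \|D^3k_t(x-y)\|\le Ct^{-3/2}\big(1+|x|/\sqrt t\,\big)^3k_t(x)\le Ct^{-5/4}k_t(x).
\]
Since $V$ grows polynomially, the region $|x|>t^{7/12}$ contributes $O(t^{-2})$ to $D^3V_t(y)$. Thus $u'\le Ct^{-5/4}u$ on $[1,\infty)$, and $u$ is bounded. But $|G_t|\to\infty$ in probability and $V$ is coercive, so $u(t)\to\infty$. This contradiction completes the proof.
\end{proof}

\subsection{Contraction of large sets}
Let $E=C(\T^n;\R^d)$ with the supremum norm, where $\T^n$ is a flat torus. We include $n=0$, which means $E=\R^d$ and $\Delta=0$. For a continuous path $h:[0,T]\to E$ with $h(0)=0$, let $\Phi_t(h,x)$ be the solution of
\[
 u_t=e^{t\Delta}x+\int_0^te^{(t-s)\Delta}b(u_s)\,ds+h(t),
\]
as long as it exists. For $K$ compact and $U$ open, let $\mathcal O_T(K,U)$ be the set of paths $h$ for which all solutions started in $K$ exist up to time $T$ and end in $U$. By Gronwall's lemma, $\mathcal O_T(K,U)$ is open in the uniform topology.

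\begin{pro}\label{pro:control}
Assume (D) or (G). Let $K\subset E$ be compact and $\e>0$. There are $T>0$ and a spatially constant $h\in C_c^\infty((0,T);\R^d)$ with $h\in\mathcal O_T(K,B(0,\e))$. If $n=0$, we can also arrange that $\|D\Phi_T(h,x)\|<\e$ for all $x\in K$.
\end{pro}

\begin{proof}
Take $R>\sup_K\|x\|$, and $\eta,\kappa$ from Theorem \ref{thm:average}. Let $\bar y$ solve $\partial_t\bar y=\Delta\bar y+b_\eta(\bar y)$ with $\bar y_0=x\in K$. By \eqref{eq:stable} and the maximum principle, $\|\bar y_t\|\le Re^{-\kappa t}$. Moreover, \eqref{eq:stable} implies $\la Db_\eta(y)e,e\ra\le-\kappa|e|^2/2$ for $y$ near $0$. So for $n=0$ also $\sup_K\|D_x\bar y_t\|\to0$. Fix $T$ at which these quantities are smaller than $\e$.

Consider the step function of period $1/k$ that spends the fraction $\pi_j$ of each period at $z_j$. Let $h_k\in C_c^\infty((0,T))$ be bounded by $\max_j|z_j|$ and agree with this function outside a subset of $[0,T]$ of measure $1/k$. Then $y^k=\Phi(h_k,x)-h_k$ satisfies
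\begin{align*}
 y^k_t-\bar y_t={}&\int_0^te^{(t-s)\Delta}\big[b(y^k_s+h_k(s))-b(\bar y_s+h_k(s))\big]ds\\
 &+\int_0^te^{(t-s)\Delta}\big[b(\bar y_s+h_k(s))-b_\eta(\bar y_s)\big]ds .
\end{align*}
The maps $(t,s,x)\mapsto e^{(t-s)\Delta}b(\bar y_s+z_j)$ are uniformly continuous on $\{0\le s\le t\le T\}\times K$. Therefore the last integral tends to zero, uniformly in $t$ and $x$. Apply Gronwall's lemma up to the first time at which $\|y^k-\bar y\|=1$. It shows that $y^k$ exists on $[0,T]$ for large $k$ and converges uniformly to $\bar y$. For $n=0$, the same argument for the linearized equation $\dot J=Db(y^k+h_k)J$ gives uniform convergence of the derivatives. Since $h_k(T)=0$, we can take $h=h_k$ with $k$ large.
\end{proof}

\section{Synchronization for SDE and SPDE}\label{sec:appl}

\subsection{SDE with non-degenerate noise}
We realize $\xi$ as the canonical process on $\Omega=\{\w\in C(\R;\R^d):\w(0)=0\}$, with $\theta_t\w=\w(t+\cdot)-\w(t)$. The $\sigma$-algebra $\F_{s,t}$ is generated by the increments within $[s,t]$. Our assumption on the noise is the following.
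\begin{itemize}
\item[(N)] $\PP$ is invariant and ergodic under $\theta$. For every $g\in\Omega$ with $\dot g\in C_c^\infty$, the law of $\w+g$ is absolutely continuous with respect to $\PP$.
\end{itemize}
Suppose that $\xi$ is centered Gaussian and that $\dot\xi$ has a spectral density $f$ with
\[
 \int(1+|k|)^{-q}\|f(k)^{-1}\|\,dk<\infty\quad\text{for some }q.
\]
Then (N) holds by the Cameron--Martin theorem. This covers $\sigma B^H$ for every invertible matrix $\sigma$ and every Hurst index $H\in(0,1)$, as well as Ornstein--Uhlenbeck forcing.

\begin{thm}\label{thm:sde}
Assume (D) or (G), and (N). Suppose that \eqref{eq:sde} generates an RDS $\varphi$ with a weak attractor $A$. Then:
\begin{enumerate}
\item $\PP(A\subset U)>0$ for every non-empty open set $U$.
\item Synchronization occurs if and only if $\varphi$ is asymptotically stable on some non-empty open set.
\item If some invariant measure $\mu$ satisfies \eqref{eq:int} and $\lambda(\mu)<0$, then synchronization occurs, and every compact set a.s.\ shrinks at rate $\lambda(\mu)$.
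\end{enumerate}
\end{thm}

\begin{proof}
We show that every non-empty open set $U$ is a target. Let $x\in U$. The control $h_1(t)=tx-\int_0^tb(sx)\,ds$ moves $0$ to $x$ in unit time. By continuity it moves some ball $B(0,\e)$ into $U$. Given a compact set $K$, we precede $h_1$ by the control from Proposition \ref{pro:control}. This shows that the open set $\mathcal O=\mathcal O_T(K,U)$ is non-empty for some $T$.

Let $\mathcal G$ be a countable family of paths $g\in\Omega$ with $\dot g\in C_c^\infty((0,T))$ whose restrictions to $[0,T]$ are dense among the continuous paths starting at $0$. For every $\w$ there is a $g\in\mathcal G$ with $(\w+g)|_{[0,T]}\in\mathcal O$. Let $\Gamma\in\F_{-\infty,0}\vee\F_{T,\infty}$ have positive probability. Adding $g$ changes no increment outside $[0,T]$, so $\w\in\Gamma$ implies $\w+g\in\Gamma$. Hence, for some $g\in\mathcal G$,
\[
 \PP\big(\w+g\in\Gamma,\ (\w+g)|_{[0,T]}\in\mathcal O\big)>0 .
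\]
By (N), $\PP(\Gamma\cap\{\w|_{[0,T]}\in\mathcal O\})>0$. So $U$ is a target.

Proposition \ref{pro:crit} now gives (1) and sufficiency in (2). Conversely, under synchronization $\diam\varphi_t(\cdot,B(0,1))\to0$ in probability, hence a.s.\ along a subsequence. Part (3) follows from (2) and Lemma \ref{lem:local}.
\end{proof}

\begin{rem}
Under (P) with $p>1$ the attractor always exists, and for Gaussian noise \eqref{eq:int} holds for every invariant measure. Both facts follow as in the next subsection, with $\zeta=\xi$ and without the linear term. Condition \eqref{eq:int} is also automatic when $b$ is one-sided Lipschitz. In the other direction, it is known that a positive exponent excludes synchronization under the integrability assumptions of the unstable manifold theorem; see \cite{Rue,SV}.
\end{rem}

\subsection{Reaction-diffusion systems with degenerate noise}
Assume (P) with $p>1$ and consider, on $E=C(\T^n;\R^d)$,
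\begin{equation}\label{eq:spde}
 du=(\Delta u+b(u))\,dt+dW,\qquad W=\sigma B+\widetilde W .
\end{equation}
Here $B$ is a Brownian motion in $\R^d$, constant in space, and $\sigma$ is invertible. The process $\widetilde W$ is an independent Wiener process, possibly cylindrical and possibly zero. We only assume that the stationary solution of $d\zeta=(\Delta-1)\zeta\,dt+dW$ has continuous paths in $E$. Examples are noise in finitely many Fourier modes including the constant ones, and space-time white noise when $n=1$.

The difference $v=u-\zeta$ solves $\partial_tv=\Delta v+b(v+\zeta)+\zeta$. Solving this equation pathwise defines a $C^1$ RDS $\varphi$ over the shift on the paths of $\zeta$. We let $\F_{s,t}$ be generated by the increments of $W$ in $[s,t]$. By (P),
\[
 \la b(v+\zeta)+\zeta,v\ra\le-\tfrac c2|v|^{p+1}\quad\text{when }|v|\ge C(1+|\zeta|).
\]
The maximum principle therefore gives
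\begin{equation}\label{eq:apriori}
 \|v_t\|\le C\Big(1+\sup_{s\le t}\|\zeta_s\|\Big)+\min\big\{\|v_0\|,\,Ct^{-1/(p-1)}\big\}.
\end{equation}
So solutions are global and $\varphi_1(\w,E)$ is bounded. By parabolic smoothing, $\varphi_2(\w,E)$ is relatively compact. Hence there is a compact absorbing set, and a random attractor exists \cite{CF}. Moreover, \eqref{eq:apriori} gives
\[
 \log\|D\varphi_t(\w,x)\|\le Ct\Big(1+\|x\|+\sup_{s\le t}\|\zeta_s\|\Big)^{p-1},
\]
and it shows that $\|x\|$ has all moments under any invariant measure. Thus \eqref{eq:int} always holds.

Call an open set $U$ \emph{accessible} if $\PP(\varphi_t(\cdot,0)\in U)>0$ for some $t>0$. Each stationary law $\rho$ of \eqref{eq:spde} is the marginal on $E$ of a Markov invariant measure \cite[Section 1.7]{Arn}. We denote the exponent of that measure by $\lambda(\rho)$.

\begin{thm}\label{thm:spde}
For \eqref{eq:spde} the following hold.
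\begin{enumerate}
\item Synchronization occurs if and only if $\varphi$ is asymptotically stable on some accessible open set.
\item Let $\rho$ be a stationary law such that every open set of positive $\rho$-measure is accessible. This holds, in particular, if the stationary law is unique. If $\lambda(\rho)<0$, then synchronization occurs and every compact set a.s.\ shrinks at rate $\lambda(\rho)$.
\item Let $\widetilde W=0$. If the SDE $dX=b(X)\,dt+\sigma\,dB$ has a stationary law with negative exponent, then \eqref{eq:spde} synchronizes on every torus.
\end{enumerate}
\end{thm}

\begin{proof}
(1): We have $\varphi_t(\w,x)=\Phi_t(\sigma B+Z,x)$ with $Z_t=\int_0^te^{(t-s)\Delta}d\widetilde W_s$. The process $Z$ is centered Gaussian in $C([0,T];E)$, so it lies in any ball around $0$ with positive probability. It is independent of $B$. Hence every spatially constant continuous path starting at $0$ belongs to the support of $\sigma B+Z$. By Proposition \ref{pro:control}, for each compact $K$ and each $\e>0$ there is a $T$ with
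\[
 \PP\big(\varphi_T(\cdot,K)\subset B(0,\e)\big)>0.
\]
Let $U$ be accessible. By continuity there are $t,\e>0$ such that $\varphi_t(\cdot,B(0,\e))\subset U$ on an $\F_{0,t}$-measurable event of positive probability. By independence, $\PP(\varphi_{T+t}(\cdot,K)\subset U)>0$, and $U$ is a target. Proposition \ref{pro:crit} gives sufficiency. Conversely, under synchronization $\diam\varphi_t(\cdot,E)\to0$ in probability, because $\varphi_2(\w,E)$ is relatively compact. So we may take $U=E$.

(2): Combine (1) with Lemma \ref{lem:local}. For the assertion on uniqueness, note that the laws of $\varphi_t(\cdot,0)$, $t\ge2$, are tight. By the Krylov--Bogolyubov argument their time averages converge weakly to the unique stationary law $\rho$. So every open set charged by $\rho$ is accessible.

(3): Regard the stationary law $\rho$ of the SDE as a measure on constant functions. Every open set that contains a constant is accessible. Along a spatially constant solution, $D\varphi_t$ is the product of $e^{t\Delta}$ and the Jacobian of the SDE flow, and it has the same norm as this Jacobian. Thus (2) applies.
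\end{proof}

\subsection{Existence of a synchronizing noise}
So far the noise was given and local stability was a hypothesis. We now choose the noise and prove synchronization without any stability assumption.

\begin{thm}\label{thm:pulses}
Assume (D) and $\la b(x),x\ra/|x|\to-\infty$ as $|x|\to\infty$. Then there is a stationary ergodic process $\xi$ with smooth paths, with $\xi$ and $\dot\xi$ bounded by a constant and $\E\dot\xi_t=0$, for which \eqref{eq:sde} synchronizes. The pullback attractor is a single point, and a.s.\ every bounded set shrinks exponentially fast.
\end{thm}

\begin{proof}
Choose $R\ge1$ such that $\la b(x),x\ra\le-1$ for $|x|\ge R$. Put $B=\bar B(0,R)$ and $L=\sup_B\|Db\|$. Let $h$ and $T$ be given by Proposition \ref{pro:control} for $K=B$ and $\e=e^{-L-1}$.

Let $\xi$ consist of copies of the pulse $h$, separated by pauses during which $\xi=0$. The lengths $\tau_k$ of the pauses are independent standard exponential variables. We take the stationary version of this process. It is a suspension over a Bernoulli shift, hence ergodic. As $\xi$ is bounded and stationary, $\E\dot\xi_t=0$.

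Since $|\dot\xi|\le\sup|\dot h|$, there is a deterministic closed ball $B'\supset B$ that is forward invariant and absorbs every bounded set in a deterministic time. Every pause longer than some constant $\tau_*$ maps $B'$ into $B$. The $k$-th pause, followed by a pulse, maps $B$ into itself with Lipschitz constant at most $e^{L\tau_k-L-1}$.

Almost surely, pauses longer than $\tau_*$ occur infinitely often in both time directions, and the averages of $L\tau_k-L-1$ tend to $-1$ in both directions. Forward in time, the image of $B'$ after $k$ cycles therefore has diameter at most $e^{-k+o(k)}$. Within the $k$-th cycle it grows by at most $e^{L'(\tau_k+T)}=e^{o(k)}$, where $L'=\sup_{B'}\|Db\|$. This proves exponential shrinking. Backward in time, we start $B'$ at the beginning of a long pause far in the past. The same bounds show that the nested compact sets $\varphi_t(\theta_{-t}\w,B')$ have diameters tending to zero. Their intersection is the pullback attractor.
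\end{proof}

Under (P) the timing of the noise is irrelevant, and only its marginal law and its speed matter. The result then extends to the systems
\begin{equation}\label{eq:rd}
 du=(M\Delta u+b(u))\,dt+dZ^\e_t\quad\text{on }\T^n,\qquad Z^\e_t=Z_{t/\e},
\end{equation}
where $M$ is any matrix with $M+M^T$ positive definite and $Z$ takes values in $\R^d$. No maximum principle is available here. We call $u$ a weak solution if $y=u-Z^\e$ belongs, locally in time, to $C(L^2)\cap L^2(H^1)\cap L^{p+1}(L^{p+1})$ and solves
\[
 \partial_ty=M\Delta y+b(y+Z^\e)
\]
in the sense of distributions. Weak solutions exist for all initial data in $L^2$ by the Galerkin method \cite{CV}. We do not need them to be unique. The case $n=0$ is \eqref{eq:sde}.

\begin{thm}\label{thm:fast}
Let $b\in C^2$ satisfy (P), and let $\eta$ be given by Theorem \ref{thm:average} with $R=\infty$. Let $Z$ be any measurable, stationary, ergodic process with marginal law $\eta$. For all sufficiently small $\e$ there are $\gamma>0$, a finite random variable $C_*$ and a spatially constant stationary solution $\bar u$ of \eqref{eq:rd} with the following property. Almost surely, for all $t\ge0$,
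\[
 \|u_t-\bar u_t\|_{L^2}\le C_*e^{-\gamma t}\|u_0-\bar u_0\|_{L^2}
\]
for every weak solution on $[0,t]$, and
\[
 \|u_0-\bar u_0\|_{L^2}\le C_*e^{-\gamma t}\|u_{-t}-\bar u_{-t}\|_{L^2}
\]
for every weak solution on $[-t,0]$. Neither the threshold for $\e$, nor $\gamma$, nor $C_*$ depends on the torus.
\end{thm}

\begin{proof}
\emph{Step 1: Preparations.} Write $\eta=\sum_j\pi_j\delta_{z_j}$ and
\[
 G(z,w)=\la b(z+w)-b(z),w\ra .
\]
By (P) there is a ball $\bar B(0,R_1)$ that is forward invariant for
\begin{equation}\label{eq:ode}
 \dot a=b(a+Z^\e_t),
\end{equation}
whatever the path of $Z$. Decrease $\kappa$ so that $\kappa<c$. By (P) there are $R_2,L>0$ such that, for $|z|\le R_1+\max_j|z_j|$,
\begin{equation}\label{eq:G}
 G(z,w)\le L|w|^2\ \text{ for all }w,\qquad G(z,w)\le-\kappa|w|^2\ \text{ for }|w|\ge R_2 .
\end{equation}
By Theorem \ref{thm:average}, $\bar G(w):=\sum_j\pi_jG(z_j,w)\le-\kappa|w|^2$ for all $w$.

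Let $a$ be any solution of \eqref{eq:ode} in $\bar B(0,R_1)$, let $u$ be any weak solution, and put $w=u-Z^\e-a$. Then
\[
 \partial_tw=M\Delta w+F,\qquad F=b(a+Z^\e+w)-b(a+Z^\e).
\]
For $\Psi\in C^2(\R^d)$ with bounded second derivatives, mollification in space gives the chain rule
\begin{equation}\label{eq:chain}
 \frac d{dt}\int\Psi(w)=-\sum_k\int\la D^2\Psi(w)\partial_kw,M\partial_kw\ra+\int\la\nabla\Psi(w),F\ra .
\end{equation}
Below, $\|\cdot\|$ is the $L^2$ norm for functions on $\T^n$. Taking $\Psi=|w|^2/2$ and using \eqref{eq:G}, we get
\begin{equation}\label{eq:crude}
 \|w_t\|\le e^{L(t-s)}\|w_s\|\quad\text{for }s\le t .
\end{equation}

\emph{Step 2: Contraction on good intervals.} Given $\ell>0$ and $\delta\in(0,1)$, call the interval $[s,s+\ell]$ \emph{good} if all the functions
\[
 q_j(t)=\int_s^t\big(1_{\{Z^\e_r=z_j\}}-\pi_j\big)dr
\]
are bounded by $\delta$ on it. We show that $\delta$ and $\ell$ can be chosen such that
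\begin{equation}\label{eq:good}
 \|w_{s+\ell}\|\le e^{-1}\|w_s\|\quad\text{on good intervals.}
\end{equation}
The constants $C$ below depend only on $b$, $\eta$ and $M$.

First we bound $a$. Let $\psi_j(a)=\la b(a+z_j),a\ra$ and $N=\frac12|a|^2-\sum_jq_j\psi_j(a)$. By \eqref{eq:stable},
\[
 \dot N=\la b_\eta(a),a\ra-\sum_jq_j\la\nabla\psi_j(a),\dot a\ra\le-2\kappa N+C\delta .
\]
Hence $|a_t|^2\le R_1^2e^{-2\kappa(t-s)}+C\delta$, and therefore
\begin{equation}\label{eq:a}
 \int_s^{s+\ell}|a_t|\,dt\le C+C\sqrt\delta\,\ell .
\end{equation}

Next take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $\bar B(0,R_2)$. Put
\[
 H_j(w)=\chi(w)G(z_j,w),\qquad\Psi(t,w)=\tfrac12|w|^2-\sum_jq_j(t)H_j(w).
\]
Each $H_j$ lies in $C_c^2$ and vanishes at $0$ together with its gradient. So, for small $\delta$,
\[
 \tfrac14|w|^2\le\Psi\le|w|^2,\qquad\la D^2\Psi\,v,Mv\ra\ge0\ \text{ for all }v\in\R^d .
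\]
Since $\partial_t\Psi=\chi\,(\bar G(w)-G(Z^\e,w))$, we have
\begin{align*}
 \partial_t\Psi+\la\nabla\Psi,F\ra={}&(1-\chi)\,G(a+Z^\e,w)+\chi\,\bar G(w)\\
 &+\chi\,\big[G(a+Z^\e,w)-G(Z^\e,w)\big]-\sum_jq_j\la\nabla H_j(w),F\ra .
\end{align*}
The first two terms on the right sum to at most $-\kappa|w|^2$. The third is at most $C|a||w|^2$, because $b\in C^2$ and $\chi$ has compact support. The fourth is at most $C\delta|w|^2$. By \eqref{eq:chain}, the function $I(t)=\int\Psi(t,w_t)$ satisfies
\[
 \dot I\le(-\kappa+C|a_t|+C\delta)\,I .
\]
Together with \eqref{eq:a} this gives
\[
 \|w_{s+\ell}\|^2\le4\exp\big(C-\kappa\ell+C\sqrt\delta\,\ell\big)\|w_s\|^2 .
\]
Fix $\delta$ so small that $C\sqrt\delta\le\kappa/2$, and then fix $\ell$ large. This proves \eqref{eq:good}.

\emph{Step 3: Conclusion.} Put $\vartheta_r=-1$ if $[r,r+\ell]$ is good, and $\vartheta_r=L\ell$ otherwise. This process is bounded, stationary and ergodic. By the ergodic theorem for $Z$, the probability that $[0,\ell]$ is good tends to one as $\e\to0$. So $\E\vartheta_0<0$ for all small $\e$.

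Let $t\ge s+\ell$ and suppose $w_t\ne0$. By \eqref{eq:crude}, the function $f(r)=\log\|w_r\|$ is finite on $[s,t]$. By \eqref{eq:crude} and \eqref{eq:good}, $f(r+\ell)-f(r)\le\vartheta_r$. Integrating over $r\in[s,t-\ell]$ gives
\[
 \int_{t-\ell}^tf-\int_s^{s+\ell}f\le\int_s^{t-\ell}\vartheta_r\,dr .
\]
By \eqref{eq:crude}, the left side is at least $\ell(f(t)-f(s))-L\ell^2$. Hence
\begin{equation}\label{eq:final}
 \|w_t\|\le\exp\Big(L\ell+\frac1\ell\int_s^{t-\ell}\vartheta_r\,dr\Big)\|w_s\|,
\end{equation}
and this is trivially true if $w_t=0$.

Apply \eqref{eq:final} to pairs of solutions of \eqref{eq:ode}. By the ergodic theorem, the solutions started from $0$ at time $-k$ converge a.s.\ as $k\to\infty$. The limit $a$ is the only solution on $\R$ that stays in $\bar B(0,R_1)$, so it is a stationary function of the noise. Put $\bar u=a+Z^\e$. Both estimates now follow from \eqref{eq:crude}, \eqref{eq:final} and the ergodic theorem, for any $0<\gamma<-\E\vartheta_0/\ell$.
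\end{proof}

\subsection{Summary, examples and open problems}
For dissipative equations with additive noise, synchronization is a local question, and a suitable noise always answers it affirmatively. We give four applications.

\emph{Gradient systems.} For Brownian noise, \cite[Section 3.1]{FGS} gives conditions under which the top exponent is negative, for instance small noise and non-degenerate global minima. Unless $V$ is convex at infinity, the conclusion there is weak synchronization. Theorem \ref{thm:sde} gives synchronization, with an almost sure exponential rate, for every such $V$ that satisfies (G) and has a weak attractor.

\emph{The vector-valued Allen--Cahn equation.} For $b(x)=x-|x|^2x$ and scalar $\sigma>0$, the SDE has a negative exponent by \cite[Section 3.1]{FGS}. By Theorem \ref{thm:spde}\,(3), spatially constant white noise of any intensity synchronizes the corresponding SPDE, for any number of components and on any torus.

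\emph{The Lorenz system.} After a translation its drift satisfies $\la b(x),x\ra\le C-c|x|^2$. By Theorem \ref{thm:pulses}, for all positive values of the parameters it is synchronized by a smooth, bounded, stationary force of mean zero.

\emph{The complex Ginzburg--Landau equation.} Equation \eqref{eq:cgl} satisfies (P) with $p=3$, and $M=1+i\alpha$ has positive definite symmetric part. By Theorem \ref{thm:fast}, a spatially constant finite-state noise synchronizes it for all $\alpha$ and $\beta$, at a rate independent of the size of the domain.

Three questions are not settled here. When $\lambda(\mu)=0$, Theorem \ref{thm:sde}\,(2) still characterizes synchronization, but we do not determine whether asymptotic stability holds. We do not know whether the noise in Theorem \ref{thm:pulses} can always be taken Gaussian. Finally, our proof of Theorem \ref{thm:average} uses either a quadratic Lyapunov function or a gradient structure. It would be interesting to know whether Theorem \ref{thm:sde} holds for every drift that has a random attractor.

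\end{document}
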